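\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\ad}{AD}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\lv}{lv}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand*\axiomfont[1]{\textsf{\textup{#1}}}
\newcommand\zfc{\axiomfont{ZFC}}
\newcommand\ch{\axiomfont{CH}}
\newcommand\ma{\axiomfont{MA}}
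\newcommand\pfa{\axiomfont{PFA}}

\title{A Dowker space of size $\aleph_1$ in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 54D20, 54G20; Secondary 03E02, 03E05}

\begin{document}
\begin{abstract}
It is proved in $\zfc$ that there is a Dowker space of size $\aleph_1$, confirming a conjecture of M.~E.~Rudin.
The space is locally countable and collectionwise ultranormal,
and there are $2^{\aleph_1}$ many pairwise nonhomeomorphic spaces of this kind.
\end{abstract}
\maketitle

\section{Introduction}
A Hausdorff space $\mathbb X$ is said to be \emph{Dowker} if $\mathbb X$ is normal and $\mathbb X\times[0,1]$ is not.
By \cite{Dowker}, these are exactly the normal spaces that fail to be countably paracompact, so none of them is countable.
Examples in $\zfc$ were given by Rudin \cite{Rudin71} at $(\aleph_\omega)^{\aleph_0}$,
by Balogh \cite{Balogh} at $2^{\aleph_0}$, by Kojman and Shelah \cite{KS} at $\aleph_{\omega+1}$,
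and very recently by Carvalho and Rodrigues \cite{CR} at $\aleph_2$.
Rudin conjectured that there is one of size $\aleph_1$ \cite[Conjecture~4]{Rudin90}.
The question is also Problem~8 on the list of Hru\v{s}\'ak and Moore \cite{HM}.

\medskip

A Dowker space of size $\aleph_1$ is known to exist under each of the following hypotheses:
\begin{enumerate}
\item[(i)] there is a Souslin tree \cite{Rudin55}, $\ch$ holds \cite{JKR}, $\clubsuit$ holds \cite{deCaux},
or there is a Luzin set \cite[p.~53]{Tod89};
\item[(ii)] a suitable instance of the guessing principle $\clubsuit_{\ad}$ of Rinot and Shalev holds \cite{RS}.
Rinot, Shalev and Todorcevic \cite{RST} derived such instances from a Luzin set, from the stick principle, and from $\diamondsuit(\mathfrak b)$;
\item[(iii)] there is an $\mathrm{HFD}_w$ matrix \cite{CR}.
As shown there, this follows from $\add(\mathcal M)=\aleph_1$, and it is consistent with $\ma+\neg\ch$.
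\end{enumerate}

None of these is a theorem of $\zfc$.
In particular, an $\mathrm{HFD}_w$ matrix gives rise to an $S$-space \cite{Juhasz},
and so do the instances of $\clubsuit_{\ad}$ at $\omega_1$ in Theorems A and B of \cite{RST} (see \cite[Theorem~C]{RS}),
whereas under $\pfa$ there are no $S$-spaces \cite{Tod83}.
It has been asked whether $\pfa$ rules out Dowker spaces of size $\aleph_1$ altogether; see the problems collected in \cite{CR}.

The main result of this paper is that the topological conclusion needs no hypothesis.
As in \cite{CR}, a space is \emph{collectionwise ultranormal} if for every discrete family of closed sets,
the space may be partitioned into clopen sets, each meeting at most one member of the family.

\begin{mainthm}\label{thma}
There exists a Dowker space of size $\aleph_1$.
It may be taken to be locally countable and collectionwise ultranormal.
\end{mainthm}

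The construction accepts any stationary subset of $\omega_1$ as a parameter.
This gives the following, which was obtained in \cite{RST} for Dowker spaces of size $\aleph_1$ from the stick principle and from $\diamondsuit(\mathfrak b)$.

\begin{mainthm}\label{thmb}
There are $2^{\aleph_1}$ many pairwise nonhomeomorphic spaces as in Theorem~\ref{thma}.
\end{mainthm}

The topological sum of a Dowker space and a discrete space is Dowker. Thus, the possible sizes are now determined.

\begin{maincor}
A cardinal is the size of a Dowker space iff it is uncountable.
\end{maincor}

The one deep result on which we rely is the coloring theorem behind Moore's $L$-space \cite{Moore}.
Moore's oscillation theory is also used in \cite{CR}, in the derivation of (iii) from $\add(\mathcal M)=\aleph_1$.
From \cite{deCaux,JKR,RS,CR} we take the plan of dividing the space into countably many levels,
in such a way that a large closed set cannot be confined to finitely many of them.
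In those works, large means uncountable.

Here, a point is a function supported on a countable interval $[\alpha,\beta)$,
and a set is large if for uncountably many $\alpha$ it has points with stationarily many $\beta$.
Moore's coloring ensures that a large set accumulates pointwise to points of all higher levels.
Pointwise convergence by itself does not distinguish stationary sets of $\beta$'s from unbounded ones,
and this gets in the way of separating a small closed set from a large one.
We therefore refine the topology by means of what we call \emph{fences}.
There are enough fences to give every nonstationary closed set a small neighborhood,
and yet no fence can prevent a stationary set from accumulating.

The refinement may make the character as large as $2^{\aleph_0}$.
We do not address the separate problem of whether $\zfc$ provides a first countable Dowker space.

\subsection{Organization of this paper}
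In Section~\ref{Sec2}, we define \emph{words} and \emph{fences}, and use them to define a space $X$.

In Section~\ref{Sec3}, we identify accumulation points of stationary subsets of $X$.

In Section~\ref{Sec4}, we construct small neighborhoods for nonstationary subsets of $X$.

In Section~\ref{Sec5}, the two are combined to prove Theorem~\ref{thma}.

In Section~\ref{Sec6}, we prove Theorem~\ref{thmb}.

\section{Words and fences}\label{Sec2}
Throughout, clubs and stationary sets of ordinals are subsets of $\omega_1$, and limit ordinals are nonzero.
For a club $D$, $\acc(D)$ is the set of all $\delta\in D$ with $\sup(D\cap\delta)=\delta>0$.
For a limit ordinal $\delta$, ``for all large $\beta<\delta$'' means ``for all $\beta$ in some final segment of $\delta$''.
For a finite set of ordinals $a$, $\langle a(i)\mid i<|a|\rangle$ is its increasing enumeration.

\subsection{The coloring}
The following is the case $l=1$ of \cite[Theorem~5.3]{Moore}, with $c:=\min\{o^*,1\}$.

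\begin{fact}[Moore]\label{moore}
There is a coloring $c:[\omega_1]^2\rightarrow2$ with the following property.
For every positive integer $k$, every uncountable pairwise disjoint family $\mathcal A\s[\omega_1]^k$,
every uncountable $B\s\omega_1$ and every $\chi:k\rightarrow2$,
there are $a\in\mathcal A$ and $\beta\in B$ such that $\max(a)<\beta$ and $c(a(i),\beta)=\chi(i)$ for all $i<k$.
\end{fact}

\begin{lemma}\label{coloring}
There is a coloring $d:[\omega_1]^2\rightarrow\omega$ with the following property.
For every stationary $S\s\omega_1$, there is $b<\omega_1$ such that, for every finite partial function $\sigma$ from $\omega_1\setminus b$ to $\omega$,
the following set is stationary:
$$S(\sigma):=\{\beta\in S\mid \forall\nu\in\dom(\sigma)\,(\nu<\beta\ \&\ d(\nu,\beta)=\sigma(\nu))\}.$$
\end{lemma}
\begin{proof}
Let $c$ be given by Fact~\ref{moore}.
For $\nu<\beta<\omega_1$, let $d(\nu,\beta)$ be the least $n<\omega$ such that $c(\omega\cdot\nu+n,\omega\cdot\beta)=1$, or $0$ if there is no such $n$.

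Suppose that $S$ is a counterexample.
For each $\xi<\omega_1$, pick a finite partial function $\sigma_\xi$ from $\omega_1\setminus\xi$ to $\omega$ and a club $C_\xi$ disjoint from $S(\sigma_\xi)$.
As $S$ is stationary, $\sigma_\xi$ is nonempty.
Find an uncountable $\Xi\s\omega_1$ such that, for $\xi\in\Xi$, the sets $\dom(\sigma_\xi)$ are pairwise disjoint
and the sequence of values of $\sigma_\xi$, listed in increasing order of the arguments, does not depend on $\xi$.
Then the sets
$$a_\xi:=\{\omega\cdot\nu+n\mid\nu\in\dom(\sigma_\xi),\ n\le\sigma_\xi(\nu)\}\qquad(\xi\in\Xi)$$
are pairwise disjoint and have a common size $k$.
Moreover, there is $\chi:k\rightarrow2$ such that, for all $\xi\in\Xi$ and $i<k$,
$\chi(i)=1$ iff $a_\xi(i)=\omega\cdot\nu+\sigma_\xi(\nu)$ for some $\nu\in\dom(\sigma_\xi)$.

Let $C$ be the diagonal intersection of $\langle C_\xi\mid\xi<\omega_1\rangle$.
By the choice of $c$, there are $\xi\in\Xi$ and $\beta\in S\cap C$ such that $\max(a_\xi)<\omega\cdot\beta$ and $c(a_\xi(i),\omega\cdot\beta)=\chi(i)$ for all $i<k$.
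For every $\nu\in\dom(\sigma_\xi)$, we then have $\xi\le\nu<\beta$ and $d(\nu,\beta)=\sigma_\xi(\nu)$.
So $\beta\in S(\sigma_\xi)\cap C_\xi$, which is a contradiction.
\end{proof}

We fix such a coloring $d$ for the rest of the paper.

\subsection{The points}
\begin{defn}
A \emph{word} is a function $x:\omega_1\rightarrow\omega+1$ such that:
\begin{itemize}
\item $\supp(x):=\{\nu<\omega_1\mid x(\nu)<\omega\}$ is an interval $[\alpha,\beta)$ with $\alpha<\beta<\omega_1$;
\item $x(\alpha)<x(\nu)$ for every $\nu\neq\alpha$.
\end{itemize}
The \emph{start}, \emph{height} and \emph{level} of $x$ are $\st(x):=\alpha$, $\h(x):=\beta$ and $\lv(x):=x(\alpha)$, respectively.
\end{defn}

For a word $p$ and an ordinal $\beta$ with $\h(p)<\beta<\omega_1$, define $p*\beta$ via
$$(p*\beta)(\nu):=\begin{cases}
\lv(p)+1+d(\nu,\beta),&\text{if }\h(p)\le\nu<\beta;\\
p(\nu),&\text{otherwise.}
\end{cases}$$
This is a word of height $\beta$, having the same start and the same level as $p$.

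\begin{defn}
$X$ is the smallest set that contains all words whose support is a singleton,
and that contains $p*\beta$ whenever $p\in X$ and $\h(p)<\beta<\omega_1$.

A subset $A\s X$ is \emph{stationary} iff $\h[A]$ is stationary.
\end{defn}

The nonstationary subsets of $X$ form a $\sigma$-ideal.

\begin{lemma}\label{points}
\begin{enumerate}
\item Every $x\in X$ of limit height $\beta$ is equal to $p*\beta$ for some $p\in X$ of height less than $\beta$;
\item For every $\beta<\omega_1$, $\{x\in X\mid\h(x)\le\beta\}$ is countable;
\item Whenever $\alpha+1<\beta<\omega_1$ and $m<\omega$, there is $x\in X$ of start $\alpha$, height $\beta$ and level $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every element of $X$ of height $\beta$ either has a singleton support or is $p*\beta$ for some $p\in X$ of smaller height.
This gives (1), and it gives (2) by induction on $\beta$.
For (3), take $p*\beta$, where $\supp(p)=\{\alpha\}$ and $p(\alpha)=m$.
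\end{proof}

\subsection{The topology}
A \emph{pattern} is a finite partial function from $\omega_1$ to $\omega+1$.
For a pattern $\sigma$, write $[\sigma]:=\{x\in X\mid\sigma\s x\}$.
Note that for every $b<\omega_1$, only countably many patterns have their domain included in $b$.

\begin{defn}\label{fence}
For $k<\omega$, a \emph{$k$-fence} is a function $F$ with domain $\omega_1$ such that:
\begin{enumerate}
\item[(F1)] For every $\beta<\omega_1$, $F(\beta)$ is a subset of $\beta\times\omega$ of size at most $k$;
\item[(F2)] For every limit $\delta<\omega_1$ and every $\gamma<\delta$, for all large $\beta<\delta$,
$$F(\beta)\cap(\gamma\times\omega)=F(\delta)\cap(\gamma\times\omega).$$
\end{enumerate}
A \emph{fence} is a $k$-fence for some $k<\omega$. For a fence $F$, let
$$U_F:=\{x\in X\mid\exists(\nu,n)\in F(\h(x))\,(x(\nu)\le n)\}.$$
\end{defn}

\begin{remark}\label{grow}
If $F$ is a fence and $\delta$ is a limit ordinal, then, as $F(\delta)$ is finite, (F2) implies that $F(\delta)\s F(\beta)$ for all large $\beta<\delta$.
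\end{remark}

The constant function with value $\emptyset$ is a fence.
If $F$ and $F'$ are fences, then so is $G:\beta\mapsto F(\beta)\cup F'(\beta)$, and $U_G=U_F\cup U_{F'}$.
Therefore, the sets $[\sigma]\setminus U_F$, for a pattern $\sigma$ and a fence $F$, form a base for a topology.
From now on, $X$ carries this topology, and $\cl$ denotes closure in $X$.

\begin{lemma}\label{clopen}
For every pattern $\sigma$, every $\gamma<\omega_1$ and every fence $F$, the following sets are clopen:
$$[\sigma],\qquad\{x\in X\mid\st(x)\le\gamma\},\qquad\{x\in X\mid\h(x)\le\gamma\},\qquad U_F.$$
In particular, $X$ is Hausdorff, zero-dimensional and locally countable.
\end{lemma}
\begin{proof}
The topology refines that of pointwise convergence, with $\omega+1$ discrete. So $X$ is Hausdorff and $[\sigma]$ is clopen.

Let $x\in X$, and suppose that $y\in X$ agrees with $x$ at $\st(x)$ and at $\gamma$.
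Then $\supp(x)$ and $\supp(y)$ are intervals containing $\st(x)$, and $\gamma$ lies in both or in neither.
Hence $\gamma$ is below both, inside both, or above both.
That is, $\st(y)\le\gamma$ iff $\st(x)\le\gamma$, and $\h(y)\le\gamma$ iff $\h(x)\le\gamma$.
This takes care of the second and third sets.

The set $U_F$ is closed by definition. Let $x\in U_F$, as witnessed by $(\nu,n)$.
There is $\gamma<\h(x)$ such that $(\nu,n)\in F(\beta)$ for every $\beta\in(\gamma,\h(x)]$:
this is trivial if $\h(x)$ is a successor, and otherwise it follows from Remark~\ref{grow}.
Then $\{y\in X\mid\gamma<\h(y)\le\h(x)\ \&\ y(\nu)=x(\nu)\}$ is a neighborhood of $x$ included in $U_F$.

Finally, local countability follows from Lemma~\ref{points}(2).
\end{proof}

\begin{defn}
A pair $(e,F)$ is \emph{suitable} for $x\in X$ iff $e$ is a finite subset of $\omega_1$ with $\st(x)\in e$,
and $F$ is a fence with $x\notin U_F$ and $F(\h(x))\s e\times\omega$.
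In this case, we let
$$N(x,e,F):=[x\restriction e]\setminus U_F.$$
\end{defn}

As $e$ can always be enlarged, these sets form a neighborhood base at $x$.

\section{Rays}\label{Sec3}
\begin{defn}
A \emph{ray} is a set of the form $T=\{p*\beta\mid\beta\in S\}$, where $p\in X$ and $S$ is a stationary set of ordinals above $\h(p)$.
We write $\st(T)$ and $\lv(T)$ for the common start and the common level of the elements of $T$.
\end{defn}

Distinct elements of a ray have distinct heights, and every stationary subset of a ray is a ray.

\begin{lemma}\label{hasray}
Every stationary $A\s X$ includes a ray.
\end{lemma}
\begin{proof}
For each limit $\beta\in\h[A]$, use Lemma~\ref{points}(1) to pick $p_\beta\in X$ of height less than $\beta$ with $p_\beta*\beta\in A$.
By Fodor's lemma and Lemma~\ref{points}(2), the map $\beta\mapsto p_\beta$ is constant on a stationary set.
\end{proof}

The next lemma shows that fences do not stop rays from accumulating.
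Its proof is where the uniform bound in (F1) is needed.

\begin{lemma}\label{oneray}
For every ray $T$, there are an ordinal $b(T)<\omega_1$ and a club $C(T)$ with the following property.
Suppose that $x\in X$, $\h(x)\in C(T)$, $(e,F)$ is suitable for $x$, and every $\nu\in e\cap\h(x)$ satisfies at least one of the following:
\begin{enumerate}
\item[(a)] $y(\nu)=x(\nu)$ for all $y\in T$;
\item[(b)] $\nu\ge b(T)$ and $\lv(T)<x(\nu)<\omega$.
\end{enumerate}
Then $N(x,e,F)$ contains an element of $T$ of height less than $\h(x)$.
\end{lemma}
\begin{proof}
Write $T=\{p*\beta\mid\beta\in S\}$, and let $b$ be given by Lemma~\ref{coloring} for $S$.
By increasing $b$, we may assume that $b\ge\h(p)$.
Call a pattern $\sigma$ \emph{admissible} if $\nu\ge b$ and $\lv(T)<\sigma(\nu)<\omega$ for all $\nu\in\dom(\sigma)$.
By the definition of $p*\beta$ and the choice of $b$, the set $T\cap[\sigma]$ is stationary for every admissible $\sigma$.

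Let $C_0$ be the set of countable limit ordinals above $b$.
Given a club $C_i$, let $C_{i+1}$ be the set of all $\delta\in C_i$ such that, for every admissible $\sigma$ with $\dom(\sigma)\s\delta$,
$$\sup(\h[T\cap[\sigma]]\cap C_i\cap\delta)=\delta.$$
Each of the sets $\h[T\cap[\sigma]]\cap C_i$ is unbounded in $\omega_1$,
and only countably many patterns lie below any given countable ordinal, so $C_{i+1}$ is again a club.

\begin{claim}\label{pass}
Suppose that $i<\omega$, $\delta\in C_{i+1}$, $\sigma$ is admissible with $\dom(\sigma)\s\delta$,
and $F$ is a fence such that $|F(\beta)\setminus F(\delta)|\le i$ for all large $\beta<\delta$.

Then, for every $\gamma<\delta$, there is $y\in T\cap[\sigma]$ such that $\gamma<\h(y)<\delta$ and $y(\nu)>n$ for all $(\nu,n)\in F(\h(y))\setminus F(\delta)$.
\end{claim}
\begin{proof}
By induction on $i$. Fix $\eta\in[b,\delta)$ such that $\dom(\sigma)\s\eta$ and $F(\delta)\s\eta\times\omega$.
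By increasing $\gamma$, we may assume that $\gamma\ge\eta$ and that, for every $\beta\in(\gamma,\delta)$,
$$F(\beta)\cap(\eta\times\omega)=F(\delta)\quad\text{and}\quad|F(\beta)\setminus F(\delta)|\le i.$$
As $\delta\in C_{i+1}$, we may pick $z\in T\cap[\sigma]$ whose height $\delta'$ lies in $C_i\cap(\gamma,\delta)$.

$\br$ If $F(\delta')=F(\delta)$, then $y:=z$ is as required. This is always the case when $i=0$.

$\br$ Otherwise, $i>0$ and $F(\delta')\setminus F(\delta)$ is a nonempty finite subset of $[\eta,\delta')\times\omega$.
As $\dom(\sigma)\s\eta$, we may extend $\sigma$ to an admissible pattern $\sigma'$ with $\dom(\sigma')\s\delta'$
such that, for all $(\nu,n)\in F(\delta')\setminus F(\delta)$, $\nu\in\dom(\sigma')$ and $\sigma'(\nu)>n$.
By Remark~\ref{grow}, for all large $\beta<\delta'$, we have $F(\delta)\subsetneq F(\delta')\s F(\beta)$,
and hence $|F(\beta)\setminus F(\delta')|\le i-1$.
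As $\delta'\in C_i$, the induction hypothesis yields $y\in T\cap[\sigma']$ such that $\gamma<\h(y)<\delta'$
and $y(\nu)>n$ for all $(\nu,n)\in F(\h(y))\setminus F(\delta')$.
Since $\sigma'\s y$, the same inequality holds for all $(\nu,n)\in F(\delta')\setminus F(\delta)$. So $y$ is as required.
\end{proof}

Set $b(T):=b$ and $C(T):=\bigcap_{i<\omega}C_i$.
Let $x,e,F$ be as in the statement of the lemma, and put $\delta:=\h(x)$.
Let $\sigma$ be the restriction of $x$ to the set of all $\nu\in e\cap\delta$ that satisfy (b). Then $\sigma$ is admissible.
Fix $k$ such that $F$ is a $k$-fence.
As $\delta\in C_{k+1}$, Claim~\ref{pass} gives $y\in T\cap[\sigma]$ such that $\h(y)<\delta$ and $y(\nu)>n$ for all $(\nu,n)\in F(\h(y))\setminus F(\delta)$.

By (a) and the choice of $\sigma$, $y$ agrees with $x$ on $e\cap\delta$. On $e\setminus\delta$, both take the value $\omega$.
So $y\in[x\restriction e]$.
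For $(\nu,n)\in F(\delta)$, suitability gives $\nu\in e$ and $x(\nu)>n$, and hence $y(\nu)>n$.
Thus $y\notin U_F$, and so $y\in N(x,e,F)$.
\end{proof}

We fix $b(T)$ and $C(T)$ as above for every ray $T$.

\begin{lemma}\label{manyrays}
Suppose that $m<\omega$, $\Xi\s\omega_1$ is uncountable, and, for each $\xi\in\Xi$, $T_\xi$ is a ray with $\st(T_\xi)>\xi$ and $\lv(T_\xi)\le m$.

Then there is a club $C$ such that, for every $x\in X$ with $\st(x),\h(x)\in C$ and $\lv(x)>m$:
\begin{enumerate}
\item $\st(x)$ is a limit ordinal in which $\Xi\cap\st(x)$ is cofinal;
\item for every neighborhood $N$ of $x$, for all large $\xi\in\Xi\cap\st(x)$, $N$ contains an element of $T_\xi$ of height less than $\h(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be the club of all limit $\delta<\omega_1$ such that $\sup(\Xi\cap\delta)=\delta$
and, for every $\xi\in\Xi\cap\delta$, $b(T_\xi)<\delta$ and $\delta\in C(T_\xi)$.
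Let $x$ be as in the statement, and put $\alpha:=\st(x)$. Clause~(1) is immediate.

For Clause~(2), we may assume that $N=N(x,e,F)$ for a pair $(e,F)$ suitable for $x$.
Let $\xi\in\Xi\cap\alpha$ be so large that $e\cap\alpha\s\xi$.
As $\xi<\h(x)\in C$, we have $\h(x)\in C(T_\xi)$. Let $\nu\in e\cap\h(x)$.

$\br$ If $\nu<\alpha$, then $\nu<\xi<\st(T_\xi)$, so that $y(\nu)=\omega=x(\nu)$ for all $y\in T_\xi$.

$\br$ If $\nu\ge\alpha$, then $\nu>b(T_\xi)$ and $\lv(T_\xi)\le m<\lv(x)\le x(\nu)<\omega$.

So Lemma~\ref{oneray} applies to $T_\xi$.
\end{proof}

\section{Nonstationary sets}\label{Sec4}
Let $D$ be a club with $0\in D$. For $\delta\in D$, write
$$\delta^D:=\min(D\setminus(\delta+1)),\qquad I_\delta:=(\delta,\delta^D],\qquad X_\delta:=\{x\in X\mid\h(x)\in I_\delta\}.$$
The intervals $I_\delta$ partition $\omega_1\setminus(\{0\}\cup\acc(D))$.
So the sets $X_\delta$, which are countable and clopen, partition $\{x\in X\mid\h(x)\notin\acc(D)\}$.

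We now show that a subset of $\bigcup_{\delta\in D}X_\delta$ can be enlarged to an open set without gaining accumulation points of height in $\acc(D)$.

\begin{lemma}\label{expand}
Suppose that $D$ is a club with $0\in D$, and that $A\s X$ satisfies $\h[A]\cap\acc(D)=\emptyset$.
Then there is an open set $U\supseteq A$ such that every $x\in\cl(U)$ with $\h(x)\in\acc(D)$ belongs to $\cl(A)$.
\end{lemma}
\begin{proof}
For $\delta\in D$, the \emph{$\delta$-trace} of a fence $F$ is the function with domain $I_\delta$ given by $\beta\mapsto F(\beta)\cap(\delta\times\omega)$.

\begin{claim}\label{traces}
For every $\delta\in D$, there are only countably many $\delta$-traces.
\end{claim}
\begin{proof}
By (F2), applied with $\gamma:=\delta$, a $\delta$-trace is locally constant on $I_\delta$ in the order topology.
As $I_\delta$ is compact, it splits into finitely many intervals on each of which the trace is constant.
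The endpoints lie in the countable set $\delta^D+1$, and the values lie in the countable set $[\delta\times\omega]^{<\omega}$.
\end{proof}

Fix $\delta\in D$. Let $Q_\delta$ be the set of all triples $q=(\sigma,k,L)$ such that $\sigma$ is a pattern with $\dom(\sigma)\s\delta$, $k<\omega$,
and there exists a $k$-fence $F$ whose $\delta$-trace is $L$ and for which
$$A\cap X_\delta\cap[\sigma]\s U_F.$$
By Claim~\ref{traces}, $Q_\delta$ is countable.
For each $q=(\sigma,k,L)\in Q_\delta$, choose one such fence $F^\delta_q$, and put
$$B^\delta_q:=(X_\delta\cap[\sigma])\setminus U_{F^\delta_q}.$$
This is a clopen set disjoint from $A$.

\begin{claim}\label{band}
For every $\delta\in D$, there is an open set $V_\delta$ with $A\cap X_\delta\s V_\delta\s X_\delta$
such that, for every $q\in Q_\delta$, the set $\{y(\delta)\mid y\in V_\delta\cap B^\delta_q\}$ is finite.
\end{claim}
\begin{proof}
Let $\langle B_i\mid i<\omega\rangle$ list the sets $B^\delta_q$ for $q\in Q_\delta$, padded with the empty set if necessary.
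Let $\langle a_j\mid j<J\rangle$ list $A\cap X_\delta$, where $J\le\omega$. For $j<J$, the set
$$O_j:=\{y\in X_\delta\mid y(\delta)=a_j(\delta)\}\setminus\bigcup\nolimits_{i\le j}B_i$$
is an open neighborhood of $a_j$. Put $V_\delta:=\bigcup_{j<J}O_j$.
If $y\in V_\delta\cap B_i$, then $y\in O_j$ for some $j<i$, and then $y(\delta)=a_j(\delta)$.
\end{proof}

Put $U:=\bigcup_{\delta\in D}V_\delta$. This is an open set including $A$.
Let $x\in X\setminus\cl(A)$ be such that $\varepsilon:=\h(x)$ is in $\acc(D)$. We shall find a neighborhood of $x$ disjoint from $U$.

Pick a pair $(e,F)$ suitable for $x$ with $N(x,e,F)\cap A=\emptyset$, and fix $k$ such that $F$ is a $k$-fence.
Put $\sigma:=x\restriction(e\cap\varepsilon)$.
Pick $\delta_0\in D\cap\varepsilon$ with $\dom(\sigma)\s\delta_0$, and let $D':=D\cap[\delta_0,\varepsilon)$.

Let $\delta\in D'$. As $\delta^D<\varepsilon$, every element of $X_\delta$ agrees with $x$ on $e\setminus\varepsilon$.
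So $X_\delta\cap[\sigma]\s[x\restriction e]$, and hence $A\cap X_\delta\cap[\sigma]\s U_F$.
Therefore, letting $L$ be the $\delta$-trace of $F$, the triple $q:=(\sigma,k,L)$ belongs to $Q_\delta$.
Put $F_\delta:=F^\delta_q$. Then $F_\delta$ is a $k$-fence with the same $\delta$-trace as $F$,
and by Claim~\ref{band} we may fix $n_\delta<\omega$ such that
\begin{equation}\label{star}\tag{$\star$}
y\in(V_\delta\cap[\sigma])\setminus U_{F_\delta}\ \implies\ y(\delta)\le n_\delta\text{ or }y(\delta)=\omega.
\end{equation}

Now, define a function $G$ with domain $\omega_1$ via
$$G(\beta):=\begin{cases}
F_\delta(\beta)\cup\{(\delta,n_\delta)\},&\text{if }\beta\in I_\delta\text{ for some }\delta\in D';\\
F(\beta),&\text{otherwise.}
\end{cases}$$

\begin{claim}
$G$ is a $(k+1)$-fence.
\end{claim}
\begin{proof}
(F1) is clear. To verify (F2), let $\beta<\omega_1$ be a limit ordinal, and let $\gamma<\beta$.

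$\br$ If $\beta\le\delta_0$ or $\beta>\varepsilon$, then $G$ agrees with $F$ at $\beta$ and at all large $\beta'<\beta$.

$\br$ If $\beta\in I_\delta$ for some $\delta\in D'$, then all large $\beta'<\beta$ are in $I_\delta$ as well, so we may appeal to (F2) for $F_\delta$.

$\br$ Otherwise, $\beta\in\acc(D)$ and $G(\beta)=F(\beta)$. Pick $\delta_1\in D\cap\beta$ above $\gamma$, and let $\beta'\in(\delta_1,\beta)$.
Either $G(\beta')=F(\beta')$, or $\beta'\in I_\delta$ for some $\delta\in D'$, in which case $\delta\ge\delta_1>\gamma$.
In the latter case, $(\delta,n_\delta)\notin\gamma\times\omega$, and $F_\delta(\beta')$ agrees with $F(\beta')$ on $\delta\times\omega$.
So, in both cases,
$$G(\beta')\cap(\gamma\times\omega)=F(\beta')\cap(\gamma\times\omega),$$
and we may appeal to (F2) for $F$.
\end{proof}

As $G(\varepsilon)=F(\varepsilon)$, we have $x\notin U_G$. So the following is a neighborhood of $x$:
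$$N:=\{y\in[\sigma]\mid\delta_0<\h(y)\le\varepsilon\}\setminus U_G.$$
Suppose that $y\in N\cap U$. Then $y\in V_\delta$ for some $\delta\in D'$.
From $y\notin U_G$, we get that $y\notin U_{F_\delta}$ and $y(\delta)>n_\delta$. So, by \eqref{star}, $y(\delta)=\omega$.
On the other hand, $\st(x)\in\dom(\sigma)$, so that $\st(x)\in\supp(y)$. As $\st(x)<\delta<\h(y)$ and $\supp(y)$ is an interval, $y(\delta)<\omega$.
This contradiction shows that $N\cap U=\emptyset$.
\end{proof}

\section{Theorem~A}\label{Sec5}
Throughout this section, $S$ is a stationary subset of $\omega_1$, and
$$\mathbb X^S:=\{x\in X\mid\h(x)\in S\}$$
carries the subspace topology.
By Lemmas \ref{points} and \ref{clopen}, $\mathbb X^S$ is a locally countable, zero-dimensional Hausdorff space of size $\aleph_1$.
By Lemma~\ref{points}(3), for every club $C$ and every $m<\omega$, there is $x\in\mathbb X^S$ with $\st(x),\h(x)\in C$ and $\lv(x)=m+1$.
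That is, Lemma~\ref{manyrays} always applies to some point of $\mathbb X^S$.

We shall use the following characterization.

\begin{fact}[Dowker, \cite{Dowker}]\label{dowker}
For a normal Hausdorff space $\mathbb X$, the following are equivalent:
\begin{enumerate}
\item $\mathbb X\times[0,1]$ is normal;
\item For every increasing open cover $\langle W_m\mid m<\omega\rangle$ of $\mathbb X$, there are closed sets $K_m\s W_m$ with $\mathbb X=\bigcup_{m<\omega}K_m$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{noshrink}
$\mathbb X^S$ fails to satisfy Clause~(2) of Fact~\ref{dowker}.
\end{theorem}
\begin{proof}
Put $W_m:=\{x\in\mathbb X^S\mid\lv(x)\le m\}$.
The level of a word is its least value, so every $y$ that agrees with $x$ at $\st(x)$ satisfies $\lv(y)\le\lv(x)$.
Hence $\langle W_m\mid m<\omega\rangle$ is an increasing open cover of $\mathbb X^S$.

Suppose that $K_m\s W_m$ are closed sets that cover $\mathbb X^S$.
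For each $\xi<\omega_1$, the set $\{x\in\mathbb X^S\mid\st(x)=\xi+1\}$ is stationary, so it has a stationary intersection with some $K_m$.
By Lemma~\ref{hasray}, there are then $m<\omega$, an uncountable $\Xi\s\omega_1$,
and rays $T_\xi\s K_m$ with $\st(T_\xi)=\xi+1$ for all $\xi\in\Xi$.
These rays have level at most $m$.
By Lemma~\ref{manyrays}, some point of $\mathbb X^S$ of level $m+1$ lies in the closure of $K_m$.
This is impossible, as $K_m$ is a closed subset of $\mathbb X^S$ included in $W_m$.
\end{proof}

\begin{theorem}\label{normal}
$\mathbb X^S$ is collectionwise ultranormal.
\end{theorem}
\begin{proof}
Let $\mathcal H$ be a discrete family of closed subsets of $\mathbb X^S$.
So the members of $\mathcal H$ are pairwise disjoint, and the union of any subfamily of $\mathcal H$ is closed in $\mathbb X^S$.
Let us say that a set $Z\s X$ is:
\begin{itemize}
\item \emph{simple} iff it meets at most one member of $\mathcal H$;
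\item \emph{good} iff there is $\mathcal H'\s\mathcal H$ such that $|\mathcal H\setminus\mathcal H'|\le1$ and $Z\cap\bigcup\mathcal H'$ is nonstationary.
\end{itemize}
Every point of $\mathbb X^S$ has a simple neighborhood in $X$.
Every countable set is good, and so is every subset of a good set.
We need to partition $\mathbb X^S$ into simple clopen sets, and we first do this with good sets in place of simple ones.

\begin{claim}\label{tworays}
If $Z\s X$ is not good, then there are rays $T^0,T^1\s Z$ such that no simple set meets both.
\end{claim}
\begin{proof}
It suffices to find rays $T^0,T^1\s Z\cap\bigcup\mathcal H$ such that no member of $\mathcal H$ meets both.

$\br$ Suppose that $Z\cap H$ is stationary for some $H\in\mathcal H$.
As $Z$ is not good, $Z\cap\bigcup(\mathcal H\setminus\{H\})$ is stationary as well. Use Lemma~\ref{hasray} to pick a ray in each of these two sets.

$\br$ Otherwise, pick a ray $T\s Z\cap\bigcup\mathcal H$.
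For $y\in T$, let $g(y)$ be the least height of an element of $T$ lying in the same member of $\mathcal H$ as $y$.
If $\{y\in T\mid g(y)<\h(y)\}$ were stationary, then by Fodor's lemma $g$ would be constant on a stationary subset of $T$,
and this subset would be included in a single member of $\mathcal H$, contrary to our assumption.
So $\{y\in T\mid g(y)=\h(y)\}$ is a ray, and it meets each member of $\mathcal H$ in at most one point. Split it into two rays.
\end{proof}

\begin{claim}\label{tail}
There is $\alpha<\omega_1$ such that $\{x\in X\mid\st(x)>\alpha\}$ is good.
\end{claim}
\begin{proof}
Suppose not. By Claim~\ref{tworays}, for each $\xi<\omega_1$ there are rays $T^0_\xi,T^1_\xi$ whose starts are above $\xi$ and such that no simple set meets both.
Find $m<\omega$ and an uncountable $\Xi\s\omega_1$ such that $\lv(T^i_\xi)\le m$ for all $\xi\in\Xi$ and $i<2$.
For $i<2$, let $C^i$ be the club given by Lemma~\ref{manyrays} for $\langle T^i_\xi\mid\xi\in\Xi\rangle$.
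Pick $x\in\mathbb X^S$ with $\st(x),\h(x)\in C^0\cap C^1$ and $\lv(x)=m+1$.
Then a simple neighborhood of $x$ meets both $T^0_\xi$ and $T^1_\xi$ for all large $\xi\in\Xi\cap\st(x)$, which is a contradiction.
\end{proof}

\begin{claim}\label{goodcover}
$\mathbb X^S$ may be partitioned into countably many good clopen sets.
\end{claim}
\begin{proof}
Let $\alpha$ be given by Claim~\ref{tail}.
For every pattern $\sigma$ such that $[\sigma]$ is not good, use Claim~\ref{tworays} to fix rays $T^0_\sigma,T^1_\sigma\s[\sigma]$ such that no simple set meets both.
For $b<\omega_1$, let $\mathcal R_b$ be the countable set of all rays $T^i_\sigma$ with $\dom(\sigma)\s b$.
By a closing-off argument, we may fix a limit ordinal $b\in(\alpha,\omega_1)$ such that $b(T)\le b$ for all $T\in\mathcal R_b$.
Let $C$ be a club included in $C(T)$ for all $T\in\mathcal R_b$.

Consider the following countably many good clopen subsets of $X$:
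\begin{itemize}
\item $\{x\in X\mid\st(x)>\alpha\}$;
\item $\{x\in X\mid\h(x)\le b\}$;
\item every good set of the form $[\sigma]$ with $\dom(\sigma)\s b$.
\end{itemize}
It suffices to show that they cover $\mathbb X^S$, since we may then disjointify them.

So let $y\in\mathbb X^S$ with $\st(y)\le\alpha$ and $\h(y)>b$.
Pick $\delta\in S\cap C$ above $\h(y)$, and put $x:=y*\delta$.
Then $x\in\mathbb X^S$, so there is a pair $(e,F)$ suitable for $x$ such that $N(x,e,F)$ is simple.
Put $\sigma:=x\restriction(e\cap b)$. As $x\restriction b=y\restriction b$, we have $y\in[\sigma]$. We claim that $[\sigma]$ is good.

Suppose not, and let $T\in\{T^0_\sigma,T^1_\sigma\}$. Then $T\in\mathcal R_b$, so that $\h(x)\in C(T)$.
As $\st(x)\in e\cap b$ and $T\s[\sigma]$, the elements of $T$ take the value $\lv(x)$ at $\st(x)$. Hence $\lv(T)\le\lv(x)$.
Let $\nu\in e\cap\h(x)$.

$\br$ If $\nu<b$, then every element of $T$ agrees with $x$ at $\nu$, since $T\s[\sigma]$.

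$\br$ If $\nu\ge b$, then $\nu\ge b(T)$ and $\st(x)<\nu<\h(x)$, so that $\lv(T)\le\lv(x)<x(\nu)<\omega$.

By Lemma~\ref{oneray}, $N(x,e,F)$ meets $T$. So a simple set meets both $T^0_\sigma$ and $T^1_\sigma$, which is a contradiction.
\end{proof}

\begin{claim}\label{simple}
Every good clopen subset $Z$ of $\mathbb X^S$ may be partitioned into simple clopen subsets of $\mathbb X^S$.
\end{claim}
\begin{proof}
Let $\mathcal H'$ witness that $Z$ is good, and put $A:=Z\cap\bigcup\mathcal H'$. Then $A$ is nonstationary, and it is closed in $\mathbb X^S$.
Fix a club $D$ with $0\in D$ and $\h[A]\cap\acc(D)=\emptyset$, and let $U$ be given by Lemma~\ref{expand}.
We use the notation of Section~\ref{Sec4}. Below, ``open'' and ``clopen'' refer to $\mathbb X^S$.

Let $\delta\in D$. Every point of $Z\cap X_\delta$ has a simple clopen neighborhood which is included in $Z\cap X_\delta$, and is either included in $U$ or disjoint from $A$.
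As $Z\cap X_\delta$ is countable, we may disjointify these neighborhoods and obtain a partition $\mathcal P_\delta$ of $Z\cap X_\delta$ into clopen sets with the same properties.
Let $\mathcal P$ be the family of all members of $\bigcup_{\delta\in D}\mathcal P_\delta$ that meet $A$, and put $P:=\bigcup\mathcal P$.
Then $P$ is open, and $A\s P\s Z\cap U$.

To see that $Z\setminus P$ is open, let $y\in Z\setminus P$.
If $y\in X_\delta$ for some $\delta\in D$, then the member of $\mathcal P_\delta$ that contains $y$ is disjoint from $P$.
Otherwise, $\h(y)\in\acc(D)$. As $y\notin A=\cl(A)\cap\mathbb X^S$, the choice of $U$ gives $y\notin\cl(U)$, and hence $y\notin\cl(P)$.

So $Z\setminus P$ is clopen. It meets no member of $\mathcal H'$, and therefore it is simple.
Thus $\mathcal P\cup\{Z\setminus P\}$ is as required.
\end{proof}

Applying Claim~\ref{simple} to each piece of the partition given by Claim~\ref{goodcover} completes the proof.
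\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma}]
We have seen that $\mathbb X^S$ is a locally countable Hausdorff space of size $\aleph_1$.
By Theorem~\ref{normal}, it is collectionwise ultranormal, and in particular normal.
By Theorem~\ref{noshrink} and Fact~\ref{dowker}, $\mathbb X^S\times[0,1]$ is not normal.
Taking $S:=\omega_1$, we get that $X$ itself is such a space.
\end{proof}

\section{Theorem~B}\label{Sec6}
As in the appendix of \cite{RST}, we tell the spaces apart by recovering a stationary set from the topology.
For a stationary $S\s\omega_1$ and $\delta<\omega_1$, write
$$\mathbb X^S_{<\delta}:=\{x\in\mathbb X^S\mid\h(x)<\delta\}.$$

\begin{lemma}\label{recover}
Let $S\s\omega_1$ be stationary. For club many $\delta<\omega_1$,
$$\delta\in S\iff\mathbb X^S_{<\delta}\text{ is not closed in }\mathbb X^S.$$
\end{lemma}
\begin{proof}
If $\delta\notin S$, then $\mathbb X^S_{<\delta}=\{x\in\mathbb X^S\mid\h(x)\le\delta\}$, which is closed by Lemma~\ref{clopen}.

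For the other direction, use Lemmas \ref{points}(3) and \ref{hasray} to pick, for each $\xi<\omega_1$, a ray $T_\xi\s\mathbb X^S$ of start $\xi+1$ and level $0$.
Let $C$ be the club given by Lemma~\ref{manyrays} for these rays and $m:=0$, and put $\alpha:=\min(C)$.
For every $\delta\in S\cap C$ above $\alpha+1$, there is $x\in\mathbb X^S$ of start $\alpha$, height $\delta$ and level $1$.
By Lemma~\ref{manyrays}, $x$ lies in the closure of $\mathbb X^S_{<\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
Suppose that $S,S'$ are stationary, and that $f:\mathbb X^S\rightarrow\mathbb X^{S'}$ is a homeomorphism.
By Lemma~\ref{points}(2), $f[\mathbb X^S_{<\delta}]=\mathbb X^{S'}_{<\delta}$ for club many $\delta<\omega_1$.
So, by Lemma~\ref{recover}, the symmetric difference of $S$ and $S'$ is nonstationary.

Now, fix a partition $\langle S_\zeta\mid\zeta<\omega_1\rangle$ of $\omega_1$ into stationary sets.
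For each nonempty $Z\s\omega_1$, put $S_Z:=\bigcup_{\zeta\in Z}S_\zeta$.
By Section~\ref{Sec5}, each $\mathbb X^{S_Z}$ is a space as in Theorem~\ref{thma}.
For $Z\neq Z'$, the symmetric difference of $S_Z$ and $S_{Z'}$ is stationary, so $\mathbb X^{S_Z}$ and $\mathbb X^{S_{Z'}}$ are not homeomorphic.
\end{proof}

\end{document}
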